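\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\newcommand{\bC}{\mathbf C}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stable integral varifolds with mean curvature in $L^p$]{Stable integral varifolds of codimension $1$ with mean curvature in $L^p$: regularity and compactness}
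\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider codimension $1$ integral $n$-varifolds with generalized mean curvature in $L^p$, $p>n$. We assume that $C^{1,\beta}$ pieces of the varifold never meet at an angle along a common boundary, and that the stability inequality holds where the varifold is already a sum of ordered $C^{1,\beta}$ graphs. We prove that the varifold is then a sum of ordered $W^{2,p}$ graphs away from a closed set of codimension $7$, and we prove a compactness theorem. The mean curvature need not satisfy any equation, and the sheets may touch on any set. The result contains the regularity theorem of Bellettini--Wickramasekera for stable CMC varifolds, and dispenses with its stationarity hypothesis and its hypothesis on touching singularities. The constant in the stability inequality may be lowered to any $\delta>\frac{n-2}{n}$, with a sharp dimension bound for each $\delta$. The proof does not rely on earlier regularity theorems for stable varifolds.
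\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to show that the regularity theory of stable codimension $1$ varifolds depends on the size of the mean curvature, and not on any equation that it satisfies.

Bellettini and Wickramasekera \cite[Theorem 2.1]{BW} study integral $n$-varifolds $V$ in an open subset of $\R^{n+1}$ under five hypotheses:
\begin{itemize}
\item[(I)] the generalized mean curvature is in $L^p_{\rm loc}$ for some $p>n$;
\item[(II)] there are no classical singularities;
\item[(III)] near a touching singularity, the two sheets coincide only on an $\Hc^n$-null set;
\item[(IV)] the $C^1$ embedded part is stationary for volume-preserving deformations, and hence has constant mean curvature (CMC);
\item[(V)] the smoothly immersed part is stable for volume-preserving deformations.
\end{itemize}
They conclude that, outside a closed set of dimension at most $n-7$, the support is locally one smooth CMC disk or two such disks that touch tangentially. Their examples show that $C^2$ regularity fails without (III) or (IV). We prove that the bound on the singular set survives without both, once the regular part is understood in the sense natural for (I).

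\subsection{Varifolds with no equation for the mean curvature}
Call a point of the support a \emph{sheet point} if $V$ is, near it, a sum of graphs of $C^{1,\beta}$ functions $u_1\le\dots\le u_q$. Call it a \emph{junction} if $V$ is, near it, a sum of $C^{1,\beta}$ hypersurfaces that meet at an angle along a common boundary. Precise statements are in Section \ref{s:main}.

\begin{theorem*}
Let $V$ satisfy {\rm(I)} and have no junctions. Suppose that the inequality
\[\delta\int|A|^2\varphi^2\le\int|\nabla\varphi|^2\]
holds locally on the set of sheet points, with $\delta=1$. Then the remaining points of the support form a closed set of dimension at most $n-7$, and the sheets are of class $W^{2,p}$. For any $\delta\in(\frac{n-2}n,1]$ the same is true with $7$ replaced by
\[m_\delta=\min\{m\in\mathbb N:\ m\ge3,\ (m-2)^2\ge4\delta(m-1)\}.\]
\end{theorem*}

As in \cite{BW}, every hypothesis other than (I) concerns a part of $V$ that is already made of $C^{1,\beta}$ pieces. The hypotheses (I)--(V) imply ours, and we recover the regularity theorem of \cite{BW} in Corollary \ref{c:BW}.

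\subsection{Earlier work}
Schoen and Simon \cite{SS} treated stable hypersurfaces whose singular set is assumed small. For minimal hypersurfaces, Wickramasekera \cite{Wic} replaced that assumption by the absence of classical singularities; see \cite{MW} for a refinement.

The work closest to ours is \cite{BW} and its sequel \cite{BW2}. The sequel allows Riemannian ambient spaces and mean curvature prescribed by a $C^{1,\alpha}$ function $g$. Its basic structural hypothesis keeps (III) on the set $\{g\neq0\}$. It also contains an abstract sheeting theorem without stationarity, in which a separate a priori hypothesis of topological type takes the place of stability. Quantitative bounds on the singular set for prescribed mean curvature are given in \cite{AMM}. Work of Bellettini and Jiang on mean curvature prescribed by a Sobolev function is listed as in preparation in \cite{BLPS}; we have not seen it. Wang and Zhou \cite{WZhou} prove $C^{1,1}$ regularity for stationary multiple membranes that are given as $C^{1,\alpha}$ graphs.

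Bellettini \cite{Bel} reproved and extended the Schoen--Simon theorem by De Giorgi iteration; for subsequent work on immersions see \cite{MX,WZ}. The range $\delta>\frac{n-2}n$ and the number $m_\delta$ come from Hong--Li--Wang \cite{HLW}, who treat minimal immersions whose singular set is assumed to have dimension less than $n-4+\frac4n$. To our knowledge the case $\delta<1$ of our theorem is new even for stationary varifolds. For stationary integral varifolds with no stability assumption, the preprint \cite{OAI} gives the bound $n-1$ on the dimension of the singular set. Under (I) alone no bound is possible, by Brakke's example \cite{Bra}.

\subsection{Additional difficulties in the present work}
We follow \cite{Wic,BW} in proving a Sheeting Theorem and a Minimum Distance Theorem together, by induction on the density. We also use the coarse blow-ups of \cite{Wic} and the Hardt--Simon inequality \cite{HS}. Three parts of the argument need a different treatment.

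First, (III) and (IV) are used in \cite{BW} to make the sheets smooth, so that stability can be applied at the next step of the induction. We show that ordered sheets always inherit the $L^p$ bound on the mean curvature (Section \ref{s:high}). We then carry out Bellettini's iteration on $W^{2,p}$ sheets, using a power of the tilt function (Section \ref{s:stab}).

Second, near a union of half-hyperplanes, \cite{Wic,BW} measure the $L^2$ distance to a cone. Nearly coincident half-hyperplanes then force a further induction and a decay statement at several scales. We use instead an excess that refers to no cone: it measures only the failure of invariance under dilations and under translations along an axis. A single first variation identity bounds the density drop by this excess. Conversely, as in the cone-splitting arguments of \cite{NV}, the drops at nearby points prevent the excess from concentrating on the axis. The blow-up analysis in between follows Simon \cite{Sim93} and \cite{Wic}. The outcome is one decay lemma, valid both for fixed angles and for angles tending to zero (Section \ref{s:fine}).

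Third, we classify the coarse blow-ups by a single further blow-up, taken at a point where the Hopf lemma applies (Section \ref{s:sheet}).

\section{Main theorems}\label{s:main}

\subsection{Definitions and statements}
Fix $n\ge2$, $p\in(n,\infty)$ and $\delta\in(\frac{n-2}n,1]$, and put $\gamma=1-\frac np$. Let $V$ be an integral $n$-varifold in an open set $U\subset\R^{n+1}$. We write $\mu=\|V\|$ for its weight, $\Theta$ for its density, $\nu$ for its unit normal (defined up to sign) and $\nabla$ for the tangential gradient. The multiplicity $1$ varifold of a hypersurface $M$ is $|M|$.

\begin{itemize}
\item[\bf(A)] There is $H\in L^p_{\rm loc}(\mu)$ such that $\int\dv_VY\,d\mu=-\int H\cdot Y\,d\mu$ for all $Y\in C^1_c(U;\R^{n+1})$.
\end{itemize}

\begin{df}
A point $X\in\spt\mu$ is a \emph{sheet point} if, after a rotation, $V$ agrees near $X$ with $\sum_{j=1}^q|\graph u_j|$, where $u_1\le\dots\le u_q$ are of class $C^{1,\beta}$ for some $\beta\in(0,1)$. The other points of $\spt\mu$ form a relatively closed set $\Sigma_V$.
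\end{df}

Ordered $C^1$ functions have equal gradients wherever they are equal. So the tangent hyperplane is single-valued and continuous on $\spt\mu\setminus\Sigma_V$. By Theorem \ref{t:high} below, (A) implies that the sheets are of class $W^{2,p}$. Thus the second fundamental form $A$ is defined almost everywhere on this set, and its trace $h$ satisfies $|h|=|H|$.

\begin{df}
A point $X$ is a \emph{junction} if near $X$ we have $V=\sum_{j=1}^N|M_j|$, where the $M_j$ are embedded $C^{1,\beta}$ hypersurfaces-with-boundary with a common boundary $\Gamma\ni X$, all points of $M_j\setminus\Gamma$ are sheet points, and the tangent half-hyperplanes of the $M_j$ at $X$ do not all lie in one hyperplane.
\end{df}

\begin{itemize}
\item[\bf(B)] $V$ has no junctions.
\item[\bf(C)] There is an integral varifold $W$ in $U\setminus\Sigma_V$, locally a sum of ordered $W^{2,p}$ graphs, with $\|W\|\le\mu$ and $\spt\|W\|=\spt\mu\setminus\Sigma_V$, such that
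\begin{equation}\label{stab}
\delta\int|A|^2\varphi^2\,d\|W\|\le\int|\nabla\varphi|^2\,d\|W\|\qquad\text{for all }\varphi\in C^1_c(U\setminus\Sigma_V).
\end{equation}
\end{itemize}
The basic choice in (C) is $W=V$. Other choices let one disregard multiplicities, as is done in \cite{BW}. We write $\Sc(U)$ for the class of varifolds satisfying (A), (B) and (C).

\begin{thm}[regularity]\label{t:reg}
Let $V$ satisfy {\rm(A)} and {\rm(B)}, and suppose that each point of $U$ has a neighbourhood in which {\rm(C)} holds. Then $\Sigma_V$ is empty if $n<m_\delta$, is discrete if $n=m_\delta$, and has Hausdorff dimension at most $n-m_\delta$ if $n>m_\delta$. Near each point of $\spt\mu\setminus\Sigma_V$, the varifold is a sum of ordered $W^{2,p}$ graphs.
\end{thm}

\begin{thm}[compactness]\label{t:cpt}
Let $V_k\in\Sc(U)$ have locally uniformly bounded mass and $L^p$ norm of the mean curvature. Then a subsequence converges as varifolds to some $V\in\Sc(U)$. Near each point of $\spt\|V\|\setminus\Sigma_V$ the convergence is that of ordered graphs, in $C^1$ and weakly in $W^{2,p}$.
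\end{thm}

\begin{rem}
We have $m_\delta=7$ for $\frac45<\delta\le1$. Suppose that \eqref{stab} holds with $\delta=1$ and an extra term $\int b\varphi^2\,d\|W\|$ on the right, where $b\in L^s_{\rm loc}(\mu)$ and $s>\frac n2$. By the H\"older and Michael--Simon inequalities, (C) then holds in small balls for any given $\delta<1$. So such terms do not affect the bound $n-7$.
\end{rem}

\subsection{Optimality of the theorems: some examples}

\begin{rem}
Any sum of ordered $W^{2,p}$ graphs satisfies the hypotheses of Theorem \ref{t:reg}; condition (C) holds in small balls because $|A|^2\in L^{p/2}$. Hence the regularity of the sheets cannot be improved, and nothing can be said about the set where they touch. In particular the theorem covers the examples in \cite[Figures 1 and 2]{BW}, multiplied by $\R^{n-1}$, which violate (IV) and (III) respectively. Condition (B) is necessary, because junctions occur along $(n-1)$-dimensional subsets of $\Sigma_V$.
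\end{rem}

\begin{rem}
The cone in $\R^{m+1}$ over a minimal product of two spheres has $|A|^2=(m-1)|X|^{-2}$. By Hardy's inequality it satisfies \eqref{stab} when $m=m_\delta$. Its product with $\R^{n-m}$ shows that the dimension bound is attained whenever $n\ge m_\delta$. For $n\ge3$ the catenoid satisfies \eqref{stab} with $\delta=\frac{n-2}n$ (see \cite{TZ}), and its blow-downs converge to a double hyperplane. So the graphical convergence in Theorem \ref{t:cpt} fails at that value of $\delta$.
\end{rem}

\subsection{Consequences for CMC varifolds}

\begin{cor}[{\cite[Theorem 2.1]{BW}}]\label{c:BW}
Hypotheses {\rm(I)--(V)} imply those of Theorem \ref{t:reg} with $\delta=1$. Moreover, near each sheet point the support is one smooth CMC graph, or two ordered smooth CMC graphs that meet only within a smooth $(n-1)$-dimensional submanifold.
\end{cor}

\begin{rem}
Our setting differs from that of \cite{BW} in two ways that matter once (III) and (IV) are dropped. The pieces at a junction may touch away from $\Gamma$, which the definition of a classical singularity does not allow. Also, stability is required on the whole set of sheet points, rather than on its $C^2$ part. We make no claim for stability on the $C^2$ part alone. We work only in Euclidean space, and Theorem \ref{t:cpt} concerns the unconstrained inequality \eqref{stab}.
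\end{rem}

\section{Main steps of the proof: Sheeting, Minimum Distance and Higher Regularity Theorems}

Write $X=(x,x_{n+1})$ and $P=\{x_{n+1}=0\}$, and let $\pi$ be the projection onto $P$. A sequence $V_k\in\Sc(U)$ is \emph{admissible} if the masses are locally bounded and $\|H_k\|_{L^p}\to0$ locally. When $U=\R^{n+1}$ we only ask that $V_k$ be defined on an exhausting sequence of balls. A \emph{classical cone} is a stationary integral cone supported on three or more distinct half-hyperplanes with a common boundary. We put $\Mc u=\dv F(Du)$, where $F(\xi)=\xi/\sqrt{1+|\xi|^2}$.

\begin{thm}[Sheeting Theorem]\label{t:sheet}
Let an admissible sequence in $B_1$ converge to $q|P|$, and let $D\Subset B_1\cap P$ be a disk. For large $k$, the part of $V_k$ above $D$ is $\sum_{j=1}^q|\graph u^j_k|$, where $u_k^1\le\dots\le u_k^q$ and $\|u^j_k\|_{W^{2,p}(D)}\to0$.
\end{thm}

Here and below, ``above $D$'' refers to a fixed thin slab about $P$.

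\begin{thm}[Minimum Distance Theorem]\label{t:md}
No admissible sequence in $B_1$ converges to a classical cone.
\end{thm}

\begin{thm}[Higher Regularity Theorem]\label{t:high}
Let $V=\sum_{j=1}^q|\graph u_j|$ satisfy {\rm(A)}, where $u_1\le\dots\le u_q$ are $C^{1,\beta}$ functions on a disk. Then $u_j\in W^{2,p}_{\rm loc}$ and
\[\Mc u_j=f_j:=\sqrt{1+|Du_j|^2}\;H(x,u_j(x))\cdot e_{n+1}.\]
\end{thm}

By the usual contradiction argument, a statement about all admissible sequences is equivalent to one in which closeness to the limit and smallness of $H$ are measured by a fixed $\eps>0$. We use both forms.

Theorem \ref{t:high} is proved directly. For the other two, fix $\theta\in\{1,\frac32,2,\dots\}$ and assume the following.

\smallskip\noindent{\sc induction hypotheses:}
\begin{itemize}
\item[(H1)] Theorem \ref{t:sheet} holds for all $q<\theta$.
\item[(H2)] Theorem \ref{t:md} holds for all cones of density less than $\theta$.
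\end{itemize}
Both are vacuous for $\theta=1$. We shall prove Theorem \ref{t:md} for cones of density $\theta$ and, if $\theta$ is an integer, Theorem \ref{t:sheet} for $q=\theta$. Throughout,
\[K_k=\{X:\ \Theta(\|V_k\|,X)\ge\theta\}.\]
We often omit the index $k$ from $\mu$, $H$ and $\nu$, and we pass to subsequences without relabelling. Unmarked integrals over subsets of $\R^{n+1}$ are with respect to $\mu$.

We use Allard's compactness theorem \cite{All} and the following standard facts.

\smallskip\noindent\emph{Monotonicity} \cite[\S17]{SimN}. Given a mass bound and $\|H\|_{L^p}\le1$, mass ratios at radii at most $s$ are non-decreasing up to an error $Cs^\gamma\|H\|_{L^p}$. Along admissible sequences, supports converge locally in Hausdorff distance and densities are upper semicontinuous. Fix a smooth non-increasing function $\varphi_0$, constant on $[0,\frac12]$ and zero on $[1,\infty)$, with $\int_{\R^n}\varphi_0(|x|)\,dx=1$. Averaging the monotonicity identity over radii gives
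\begin{equation}\label{mono}
\frac1{\omega_n}\int_{B_{1/2}(Z)}\frac{((X-Z)\cdot\nu)^2}{|X-Z|^{n+2}}\le\int\varphi_0(|X-Z|)\,d\mu-\Theta(Z)+C\|H\|_{L^p(B_1(Z))}.
\end{equation}

\noindent\emph{Tilt is controlled by height} \cite[\S22]{SimN}. We have $|\nabla x_{n+1}|^2=1-\nu_{n+1}^2$ and
\begin{equation}\label{cacc}
\int_{B_s(Y)}|\nabla x_{n+1}|^2\le Cs^{-2}\int_{B_{2s}(Y)}x_{n+1}^2+Cs^2\int_{B_{2s}(Y)}|H|^2.
\end{equation}

\noindent\emph{Lipschitz approximation} \cite[Corollary 3.11]{Alm}; see also \cite[Proposition 4.1]{BW}. Let an admissible sequence in $U$ converge to $q|P|$, and let $D\Subset D'\Subset U\cap P$ be disks. For large $k$ there are ordered $1$-Lipschitz functions $u^1_k,\dots,u^q_k$ on $D$, tending uniformly to $0$, and sets $N_k\subset D$, such that $V_k=\sum_j|\graph u^j_k|$ above $D\setminus N_k$ and
\begin{equation}\label{lip}
|N_k|+\mu(\pi^{-1}N_k)\le C\Big(\int_{\pi^{-1}D'}|\nabla x_{n+1}|^2+\|H\|_{L^p(\pi^{-1}D')}\Big).
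\end{equation}

\noindent\emph{Elliptic estimate.} Let $\Mc u=f\in L^p$ weakly in the unit disk, with $\sup|Du|$ small depending on $n$ and $p$. Difference quotients and the Calder\'on--Zygmund inequality \cite[Chapters 8 and 9]{GT} give, for every affine function $\ell$,
\begin{equation}\label{ell}
\|u-\ell\|_{W^{2,p}(B^n_{1/2})}\le C\big(\|u-\ell\|_{L^2(B^n_1)}+\|f\|_{L^p(B^n_1)}\big).
\end{equation}
If $u\in C^1$, then $u\in W^{2,p}_{\rm loc}$ without any smallness. Recall that $W^{2,p}\subset C^{1,\gamma}$.

\section{Proof of the Higher Regularity Theorem}\label{s:high}

Vertical variations give $\sum_j\Mc u_j=\sum_jf_j$ weakly. It suffices to show that $\Mc u_j=f_j$ weakly for each $j$, which we do by induction on $q$. The case $q=1$ is clear.

Let $T=\{u_1=u_q\}$ and $d=\dist(\cdot,T)$. Off $T$ the varifold splits locally into two disjoint pieces with fewer sheets, so $\Mc u_j=f_j$ there. Put $w=u_{j+1}-u_j\ge0$ and $f=f_{j+1}-f_j$. Write $F(Du_{j+1})-F(Du_j)=aDw$, where the matrix $a$ is symmetric, uniformly elliptic and $C^{0,\beta}$. Then $\dv(aDw)=f$ off $T$, while $w$, $Dw$ and $f$ vanish on $T$.

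Fix $s\in(n,p)$. Let $x\notin T$ lie in a fixed compact set, with $d=d(x)$ small, and choose $y\in T\cap\partial B_d(x)$. On $B_d(x)$ write $w=w_0+w_1$, where $\dv(aDw_1)=f$ and $w_1=0$ on the boundary. The global $C^{1,\beta'}$ estimate \cite[\S8.11]{GT} gives
\[\sup|Dw_1|\le Cd\,m(x),\qquad m(x)=\Big(d^{-n}\int_{B_d(x)}|f|^s\Big)^{1/s}.\]
The function $w_0$ solves the homogeneous equation, is non-negative, and vanishes at $y$. Hence the Hopf inequality $w_0(x)\le Cd\,|Dw_0(y)|$ holds. Indeed, by Harnack's inequality $w_0$ dominates $c\,w_0(x)$ times the solution in $B_d(x)\setminus B_{d/2}(x)$ with boundary values $1$ inside and $0$ outside. After rescaling, that solution is $C^1$-close to the corresponding one for constant coefficients, so its normal derivative at $y$ is bounded below.

Now $Dw_0(y)=-Dw_1(y)$, and $|Dw_0(x)|\le Cw_0(x)/d$ by the interior estimate. Therefore
\[|Dw(x)|\le Cd(x)\,m(x).\]
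The maximal function theorem shows that $|Dw|/d$ is locally integrable on the complement of $T$, up to $T$. Test the equation with $\varphi\min\{1,(d/\eps-1)^+\}$. The error caused by the cut-off is at most $C\int_{\{0<d<2\eps\}\cap\spt\varphi}|Dw|/d$, which tends to $0$. So $\Mc u_{j+1}-\Mc u_j=f_{j+1}-f_j$ on the whole disk. Together with the equation for the sum, this proves the theorem. \qed

\smallskip
We record two facts about sheets. The first is needed because, where sheets touch, a function of $\nu$ need not be the restriction of a Lipschitz function on $\R^{n+1}$.

\begin{lem}\label{l:test}
Let $V$ satisfy {\rm(A)}. Let $\varphi$ be continuous on $\spt\mu$, of class $W^{1,2}$ on each sheet, and compactly supported away from $\Sigma_V$. Then $\varphi$ is a limit, uniformly and in $W^{1,2}(\mu)$, of functions in $C^1_c(U\setminus\Sigma_V)$.
\end{lem}

\begin{proof}
By a partition of unity we may work in one chart. Let $\varphi^j(x)=\varphi(x,u_j(x))$. The difference $d^j=\varphi^{j+1}-\varphi^j$ is continuous and vanishes on $\{u_j=u_{j+1}\}$. Mollifying $\operatorname{sgn}(d^j)(|d^j|-\eps)^+$, we approximate it by a smooth function $\tilde d^j$ supported in $\{u_j<u_{j+1}\}$. Let $\tilde\varphi^1$ be a mollification of $\varphi^1$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. The function
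\[\tilde\varphi^1(x)+\sum_j\tilde d^j(x)\,\chi\Big(\frac{x_{n+1}-u_j(x)}{u_{j+1}(x)-u_j(x)}\Big)\]
is $C^1$, and equals $\tilde\varphi^1+\sum_{j<i}\tilde d^j$ on the $i$-th sheet. It remains to cut it off in $x_{n+1}$, away from the sheets.
\end{proof}

\begin{lem}\label{l:lim}
Let $V_k\in\Sc(U)$ converge to $V$. Suppose that each point of $\spt\|V\|$ has a cylindrical neighbourhood in which, for large $k$, the $V_k$ are sums of ordered graphs bounded in $W^{2,p}$. Then $\Sigma_V=\emptyset$ and $V$ satisfies {\rm(C)}.
\end{lem}

\begin{proof}
The graphs converge in $C^1$ and weakly in $W^{2,p}$. In such a cylinder, the varifold $W_k$ of (C) is also a sum of ordered graphs, and has no more sheets than $V_k$. The derivatives of these graphs agree almost everywhere with those of sheets of $V_k$, so they too are bounded in $W^{2,p}$. A subsequential limit $W$ of the $W_k$ has the required structure and support, and \eqref{stab} passes to the limit by weak lower semicontinuity.
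\end{proof}

\section{Consequences of stability}\label{s:stab}

If $\Hc^{n-2}(\Sigma_V)=0$, the area bounds give Lipschitz functions $\chi_i$ with values in $[0,1]$ that vanish near any given compact part of $\Sigma_V$, tend to $1$ almost everywhere, and satisfy $\int|\nabla\chi_i|^2\to0$. We refer to these as the capacity cut-offs.

\begin{prop}\label{p:small}
For every $q$, Theorem \ref{t:sheet} holds for sequences with $\Hc^{n-2}(\Sigma_{V_k})=0$.
\end{prop}

\begin{proof}
\emph{Step 1: a pointwise inequality.} Choose $a\in(0,1)$ and $\delta'$ with
\[\tfrac{n-2}n<\tfrac{n-1}n\,a<\delta'<\delta.\]
On $S^n$ let $g=(1-\nu_{n+1}^2)^{1/2}$ and $G=g^a$. Where $g>0$, put $Q(A)=\sum_i\operatorname{Hess}G(Ae_i,Ae_i)$, with $e_i$ an orthonormal basis of $\nu^\perp$. Suppose that $A\ne0$ is symmetric and trace-free, and let $e$ be a unit vector along the meridian. Then $t=|Ae|^2/|A|^2\le\frac{n-1}n$, and
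\[\frac{Q(A)}{|A|^2}=a\,g^{a-2}(1-g^2)\big(1-t(2-a)\big)-t\,a\,g^a.\]
By the choice of $a$, both $1-t(2-a)$ and $\delta'-ta$ are bounded below by positive constants. Hence
\[Q(A)+\delta'G|A|^2\ge c_0(1-g^2+g^a)|A|^2\ge c_0|A|^2.\]
Fix any $\kappa\in(0,c_0/2)$; constants may now depend on $\kappa$. For $s\in[\kappa/2,\kappa]$ let $f=(G(\nu)-s)^+$. Splitting off the trace $h$ of $A=\nabla\nu$, we obtain
\begin{equation}\label{point}
Q(A)+\delta'f|A|^2\ge c|A|^2-Ch^2\qquad\text{on }\{f>0\}.
\end{equation}

\emph{Step 2: a Caccioppoli inequality.} In this step and the next, integrals are with respect to $\|W\|$. On a $W^{2,p}$ graph, each bounded tangential $W^{1,2}$ vector field $Y$ with compact support satisfies
\[\int\sum_iD_{e_i}Y\cdot Ae_i=\int h\dv Y.\]
For smooth graphs this is the Codazzi equation, and the general case follows by approximation. Let $\varphi$ be Lipschitz and compactly supported away from $\Sigma_V$, and take $Y=\varphi^2f\,(\nabla^{S^n}G)(\nu)$. Both integrands are unchanged when $\nu$ is replaced by $-\nu$. Summing over sheets with a partition of unity, we get
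\[\int\varphi^2\big(|\nabla f|^2+fQ(A)\big)+2\varphi f\,\nabla\varphi\cdot\nabla f=\int h\dv Y,\]
where $|\dv Y|\le C(|\varphi|f|\nabla\varphi|+\varphi^2|\nabla f|+\varphi^2f|A|)$. By Lemma \ref{l:test} we may use $f\varphi$ in \eqref{stab}. Multiply that inequality by $\lambda=\delta'/\delta<1$ and add it to the identity:
\[\int\varphi^2\Big[(1-\lambda)|\nabla f|^2+f\big(Q(A)+\delta'f|A|^2\big)\Big]\le\int\lambda f^2|\nabla\varphi|^2-2(1-\lambda)\varphi f\,\nabla\varphi\cdot\nabla f+h\dv Y.\]
Since $f\le1$, \eqref{point} and Young's inequality give
\begin{equation}\label{dg}
\int|\nabla(f\varphi)|^2\le C\int_{\{f>0\}}|\nabla\varphi|^2+|H|^2\varphi^2.
\end{equation}
The Michael--Simon inequality \cite{MS} also applies to $f\varphi$:
\[\|f\varphi\|_{L^{n/(n-1)}}\le C\int|\nabla(f\varphi)|+|H|f|\varphi|.\]
Using the capacity cut-offs, both inequalities extend to all compactly supported Lipschitz $\varphi$.

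\emph{Step 3: iteration.} Fix $r_\infty<r_0<1$. Put $r_i=r_\infty+2^{-i}(r_0-r_\infty)$, $s_i=\kappa(1-2^{-i-1})$ and $y_i=\|W\|(\{G>s_i\}\cap B_{r_i})$. Apply Step 2 at the level $s_i$, with $\varphi$ a cut-off between $B_{r_{i+1}}$ and $B_{r_i}$. H\"older's inequality yields
\[2^{-i}y_{i+1}^{1-1/n}\le C2^iy_i^{1-1/p}.\]
Since $p>n$, the sequence $y_i$ tends to $0$ if $y_0$ is small. That is so for large $k$, by varifold convergence. Thus $G\le\kappa$ at all sheet points in $B_{r_\infty}$.

\emph{Step 4: graphs.} Take $\kappa$ small, and let $D'$ be a disk slightly larger than $D$. The set $D'\setminus\pi(\Sigma_{V_k})$ is open and connected, and above it $V_k$ is locally a sum of ordered graphs with small gradient. Their number is constant, and equals $q$ by convergence of mass. So they define $q$ ordered functions, which satisfy the equations of Theorem \ref{t:high}. As $\Hc^{n-1}(\pi(\Sigma_{V_k}))=0$, they extend to Lipschitz weak solutions on $D'$. Now apply \eqref{ell}.
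\end{proof}

\begin{prop}\label{p:strat}
Assume {\rm(H1)} and {\rm(H2)}, and let $V\in\Sc(U)$ have $\Theta<\theta$ everywhere. Then $\Sigma_V$ satisfies the conclusions of Theorem \ref{t:reg}. In particular $\Hc^{n-2}(\Sigma_V)=0$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of cones of density less than $\theta$ that are limits of admissible sequences. It contains the tangent cones of $V$, and all tangent cones of its own members. The spine of a cone is the subspace of translations that preserve it. We claim that if $\bC\in\mathcal C$ has spine of dimension $n-m$, with $m<m_\delta$, then $\bC$ is supported on a hyperplane.

We use induction on $m$. For $m\le1$ the claim follows from (H2). Let $m\ge2$ and write $\bC=\bC_0\times\R^{n-m}$. Off the spine, tangent cones of $\bC$ have larger spines, so they are planar. By (H1), Lemma \ref{l:lim} applies there to a sequence converging to $\bC$. The limiting sheets solve the minimal surface equation, so any two that touch coincide. Hence the link of $\bC_0$ is a smooth embedded minimal hypersurface of $S^m$, of dimension $d=m-1$, and \eqref{stab} holds with multiplicity $1$ on each component of the regular part of $\bC$. If the link is totally geodesic it is a single equator, and we are done. This is automatic for $m=2$.

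Otherwise we use Simons' argument \cite{Simons}, in the form given for $\delta$-stability in \cite{HLW}. Separation of variables in \eqref{stab} gives, on the link,
\[\delta\int|A|^2\psi^2\le\int|\nabla\psi|^2+\frac{(m-2)^2}4\int\psi^2.\]
Let $b=(|A|^2+\eps)^{1/2}$. Simons' identity and the refined Kato inequality give
\[b\Delta b\ge\tfrac2d|\nabla b|^2+d|A|^2-|A|^4.\]
Since $\delta>1-\frac2d$, the function $\psi=b^\delta$ satisfies $\psi\Delta\psi\ge\delta b^{2\delta-2}(d|A|^2-|A|^4)$. Substituting this $\psi$ and letting $\eps\to0$, we find $\delta d\le(m-2)^2/4$. This contradicts $m<m_\delta$, and the claim follows.

By (H1), no tangent cone at a point of $\Sigma_V$ is planar. So all such cones have spines of dimension at most $n-m_\delta$. The set of points with this property has dimension at most $n-m_\delta$, by Almgren's stratification theorem (see \cite{Whi}), and is empty if $n<m_\delta$. Let $n=m_\delta$, and suppose that $X_i\to X$ are distinct points of $\Sigma_V$. Blow up at $X$ at the scales $|X_i-X|$. By (H1), the limit cone has a point of the unit sphere at which no tangent cone is planar. But tangent cones at that point have non-trivial spines, contrary to the claim.
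\end{proof}

From now on we assume (H1) and (H2).

\section{Coarse blow-ups}\label{s:coarse}

Let $\theta=q$ be an integer, and let $B$ be a ball centred on $P$, or $\R^{n+1}$. An admissible sequence in $B$ is \emph{flat with scales $\alpha_k\to0$} if it converges to $q|P|$ and
\[\int_{B'}x_{n+1}^2+\|H_k\|_{L^p(B')}\le C(B')\,\alpha_k^2\qquad\text{for all }B'\Subset B.\]
By \eqref{cacc}, the right-hand side of \eqref{lip} is $O(\alpha_k^2)$. So the functions $u_k^j/\alpha_k$ are locally bounded in $W^{1,2}$. A subsequence converges, locally in $L^2$ and weakly in $W^{1,2}$, to functions $v^1\le\dots\le v^q$ on $B\cap P$. We call $v=(v^j)$ a \emph{blow-up}, and write $\bar v$ for the average of the $v^j$.

The supports converge to $P$, so \eqref{lip} also gives
\begin{equation}\label{stretch}
\int f\Big(x,\frac{x_{n+1}}{\alpha_k}\Big)d\mu\longrightarrow\sum_j\int f(x,v^j(x))\,dx
\end{equation}
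whenever $f$ is continuous, compactly supported in $x$, and of at most quadratic growth in the last variable. In particular $v$ is determined by the weak limit of the \emph{stretched measures}, the images of $\|V_k\|$ under $(x,t)\mapsto(x,t/\alpha_k)$. We may also assume that the sets $K_k$ converge, in the sense of Kuratowski, to a relatively closed set $K_\infty\subset B\cap P$.

\begin{lem}\label{l:coarse}
\begin{itemize}
\item[(a)] The function $\bar v$ is harmonic.
\item[(b)] Locally off $K_\infty$, the $V_k$ are sums of ordered graphs which, divided by $\alpha_k$, converge in $C^1$ to the $v^j$. There each $v^j$ is harmonic.
\item[(c)] Let $Z_k\in K_k$ converge to $z\in K_\infty$. Then $(Z_k)_{n+1}/\alpha_k\to\bar v(z)$. With $R=|x-z|$, and with $\sigma,C>0$ locally uniform in $z$,
\begin{equation}\label{hs}
\sum_j\int_{B^n_\sigma(z)}R^{2-n}\Big|\partial_R\frac{v^j-\bar v(z)}R\Big|^2dx\le C.
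\end{equation}
\item[(d)] The differences $v^{j+1}-v^j$ are continuous and subharmonic, and vanish on $K_\infty$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), use the field $\varphi(x)e_{n+1}$ in (A). By \eqref{lip}, $\sum_j\int F(Du^j_k)\cdot D\varphi=O(\alpha_k^2)$. Divide by $\alpha_k$ and pass to the limit. Part (b) follows from Propositions \ref{p:strat} and \ref{p:small} and from \eqref{ell}.

For (c), write $Z_k=(z_k,t_k)$ and apply \eqref{mono} at the scale $2\sigma$. Since $\varphi_0$ is non-increasing, we may replace $|X-Z_k|$ by $|x-z_k|$ on the right-hand side. By \eqref{lip} and $\Theta(Z_k)\ge q$,
\[\int_{B_\sigma(Z_k)}\frac{((X-Z_k)\cdot\nu)^2}{|X-Z_k|^{n+2}}\le C\alpha_k^2.\]
The function $(X-Z_k)\cdot\nu+t_k\nu_{n+1}$ is $O(\alpha_k)$ in $L^2$, so $t_k=O(\alpha_k)$. Let $t$ be a limit of $t_k/\alpha_k$. On the graphs, $(X-Z_k)\cdot\nu$ is comparable to $u^j_k-t_k-(x-z_k)\cdot Du_k^j$. Lower semicontinuity gives \eqref{hs} with $t$ in place of $\bar v(z)$.

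Integrating along rays and using the Cauchy--Schwarz inequality, we deduce that
\[\rho^{-n}\int_{B^n_\rho(z)}|v^j-t|^2\le C\rho^2|\log\rho|\qquad\text{for small }\rho.\]
Hence $t=\bar v(z)$, and the differences vanish almost everywhere on $K_\infty$. By (b) and the mean value property they are bounded by $C\dist(\cdot,K_\infty)^{1/2}$ near $K_\infty$. So they are continuous. Being non-negative, and harmonic where positive, they are subharmonic.
\end{proof}

\section{Excess decay near a union of half-hyperplanes}\label{s:fine}

Write $X=(\xi,y)$, where $\xi=(x_1,x_{n+1})=re^{i\vt}$ and $y\in\R^{n-1}$. Split $\nu=(\nu_\xi,\nu_y)$ accordingly, and let $L=\{\xi=0\}$. We say that an admissible sequence in $\R^{n+1}$ is \emph{asymptotic to a model} in either of two cases.

\smallskip\noindent\emph{Type I.} The sequence converges to a classical cone $\bC$ with spine $L$ and density $\theta$. We put $\alpha_k=1$ and $\bC_k=\bC$.

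\smallskip\noindent\emph{Type II.} We have $\theta=q\in\mathbb N$, the sequence is flat with scales $\alpha_k$, and $\|H_k\|_{L^p(B_R)}=o(\alpha_k^2)$ for every $R$. Its blow-up along the whole sequence is
\begin{equation}\label{model}
u^j=a_j^+\max\{x_1,0\}+a_j^-\max\{-x_1,0\},\qquad\sum_ja_j^+=\sum_ja^-_j=0,
\end{equation}
where neither of the vectors $a^+$, $a^-$ is zero. We put $\bC_k=\sum_j|\graph\alpha_ku^j|$.

\smallskip
In both cases $\bC_k$ consists of $N=2\theta$ half-hyperplanes, counted with multiplicity, at angles $\vt_j^0$ that may depend on $k$. Let $S=\operatorname{diag}(\alpha_k,1)$, acting on the $\xi$-plane. The rescaled normals $S^{-1}(ie^{i\vt_j^0})$ converge to vectors $\bn_j$ that \emph{span $\R^2$}. For type II these are $(-a^+_j,1)$ and $(-a^-_j,-1)$.

\begin{prop}\label{p:junction}
No sequence is asymptotic to a model.
\end{prop}

We prove this by finding a junction in $V_k$ for large $k$. Constants in this section depend only on $n$, $p$, $\delta$ and the model. The excess is
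\[\Ec(Z,s)^2=\min_{L'}\ s^{-n}\int_{B_s(Z)}\Big(\frac{((X-Z)\cdot\nu)^2}{s^2}+|\pi_{L'}\nu|^2\Big)+s^\gamma\|H\|_{L^p(B_s(Z))},\]
where $L'$ ranges over $(n-1)$-dimensional subspaces and $\pi_{L'}$ is the orthogonal projection. It is scale invariant. We write $\Ec(s)=\Ec(0,s)$.

\subsection{First properties}

\begin{lem}\label{l:first}
Let $V_k$ be asymptotic to a model.
\begin{itemize}
\item[(a)] On compact subsets of $\{r>0\}$ and for large $k$, $V_k$ is the sum of $N$ graphs $\vt=\vt_j(r,y)$, made of sheet points, with $\|\vt_j-\vt_j^0\|_{C^1}=o(\alpha_k)$.
\item[(b)] For $Y\in L$ and $s>0$ we have $\limsup_k\int_{B_s(Y)}|S^{-1}\nu_\xi|^2\le Cs^n$.
\item[(c)] The sets $K_k$ converge to $L$, locally in Hausdorff distance.
\item[(d)] We have $\Ec(R)=o(\alpha_k)$ for every $R$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Type II.} Off $L$ we have $u^q>u^1$, and along $L$ the function $u^q$ is not differentiable. So Lemma \ref{l:coarse}(b),(d) gives $K_\infty=L$ for every subsequence, and (a) and (c) follow. By \eqref{cacc} and \eqref{stretch},
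\[\limsup_k\alpha_k^{-2}\int_{B_s(Y)}|\nabla x_{n+1}|^2\le Cs^n,\]
which gives (b). For (d), take $L'=L$. The set $\{r<\tau\}$ contributes at most $C(R)\tau\alpha_k^2$ for large $k$, by the same bound and \eqref{stretch}. The rest is $o(\alpha_k^2)$ by (a).

\emph{Type I.} By stationarity, the multiplicity of each half-hyperplane is less than the sum of the other multiplicities, and hence less than $\theta$. So (H1) gives (a), and all limit points of $K_k$ lie in $L$. Parts (b) and (d) follow from varifold convergence.

It remains to show that $K_k$ has no gaps along $L$. We adapt the slicing argument of \cite{SS}. Suppose that, along a subsequence, $K_k$ misses a ball centred on $L$, which we may take to be $B_4$. By Proposition \ref{p:strat}, \eqref{stab} and the capacity cut-offs, $\int_{B_3\cap\spt\mu}|A|^2d\Hc^n\le C$.

Choose two half-hyperplanes of $\bC$ whose directions $\omega_1,\omega_2\in\R^2$ are independent, and let $\Pi_1,\Pi_2$ be the hyperplanes containing them. Fix $\eta>0$, small depending on the angle between $\Pi_1$ and $\Pi_2$, and let $\tau$ be small. For almost every $y$ with $|y|<1$, the slice $\R^2\times\{y\}$ misses $\Sigma_{V_k}\cap B_4$. We may also assume that $\nu$ is absolutely continuous along the slice, in a countable family of charts in which the sheets are graphs over $\Pi_1$ or $\Pi_2$.

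By (a), the slice contains a point of the support near $\tau\omega_i$ where the tangent hyperplane makes an angle less than $\eta/2$ with $\Pi_i$. From this point, follow the sheets within the slice in the direction $-\omega_i$. While the angle stays below $\eta$, we can continue the curve as a graph over $\R\omega_i$ of slope at most $2\eta$, made of finitely many arcs of sheets. If both curves could be continued for a length $2\tau$ of their axes, they would cross. The tangent hyperplane at the crossing would be within $\eta$ of both $\Pi_1$ and $\Pi_2$, which is impossible. So the angle increases by $\eta/2$ along one of the curves. Hence the integral of $|A|$ over the part of the slice in $\{r<2\tau\}$ is at least $\eta/2$. By the coarea formula, for large $k$,
\[c\eta\le\int_{\spt\mu\cap\{r<2\tau,\ |y|<1\}}|A|\,d\Hc^n\le C\tau^{1/2}.\]
This is false for small $\tau$.
\end{proof}

\subsection{The decay lemma}

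\begin{lem}\label{l:decay}
Let $V_k$ be asymptotic to a model, with $0\in K_k$, and let $\rho\in(0,\frac14)$. For large $k$,
\[\Ec(\rho)^2\le C\rho^\gamma\,\Ec(8)^2,\]
and $[\nu]_{C^{0,\gamma}}\le C\Ec(8)$ on each of the $N$ graphs in $B_4\cap\{r>\frac14\}$.
\end{lem}

\begin{proof}
It is enough to prove this along a subsequence of any given sequence. Write $\Ec=\Ec(8)$. Then $\Ec=o(\alpha_k)$ and $\|H\|_{L^p(B_8)}\le C\Ec^2$. We assume $\Ec>0$; otherwise the first assertion is trivial and the second follows from Step 1.

\emph{Step 1: the blow-up.} Let $L'$ attain the minimum in $\Ec$. By Lemma \ref{l:first}(a), each unit vector $e\in L'$ satisfies $e_\xi\cdot ie^{i\vt_j^0}=o(\alpha_k)$ for all $j$. Since the $\bn_j$ span, $Se_\xi=o(\alpha_k)$. So $L'$ is carried to $L$ by a rotation that tends to the identity and moves $e_{n+1}$ by $o(\alpha_k)$. Such rotations keep the sequence asymptotic to the model, and we may assume that $L'=L$. Then
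\begin{equation}\label{base}
\int_{B_8}(\xi\cdot\nu)^2+|\nu_y|^2\le C\Ec^2.
\end{equation}
On the $j$-th graph, with $J=(1+r^2|D\vt_j|^2)^{1/2}$, the area element is $J\,dr\,dy$ and
\[\nu=J^{-1}(e_\vt-rD\vt_j),\qquad\xi\cdot\nu=-J^{-1}r^2\partial_r\vt_j,\qquad\nu_y=-J^{-1}rD_y\vt_j.\]
Let $B^+_s=\{(r,y):r>0,\ r^2+|y|^2<s^2\}$, and let $\bar\vt_j$ be the mean of $\vt_j$ over $B_7^+\cap\{r>1\}$. By \eqref{base} and Poincar\'e's inequality, $\vt_j-\bar\vt_j=O(\Ec)$ in $W^{1,2}_{\rm loc}(B^+_7)$. Regard the sheet as a graph over the half-hyperplane at angle $\bar\vt_j$, and apply Theorem \ref{t:high} and \eqref{ell}. This gives the same bound in $W^{2,p}_{\rm loc}$, and with it the H\"older estimate. Since $H=O(\Ec^2)$ in $L^p$,
\[\Ec^{-1}r(\vt_j-\bar\vt_j)\longrightarrow w_j\quad\text{in }C^1_{\rm loc}(B_7^+),\]
where $w_j$ is harmonic. On each compact subset of $B_7^+$, $w_j$ has bounds that do not depend on the sequence. By \eqref{base}, $D_yw_j\in L^2(B_7^+)$.

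\emph{Step 2: estimates at points of high density.} We claim that, for large $k$, every $Z=(\zeta,\eta)\in K_k\cap B_3$ satisfies
\begin{equation}\label{key}
|S\zeta|^2+\mathcal D(Z)\le C\Ec^2,\qquad\text{where }\mathcal D(Z)=\int_{B_{1/2}(Z)}\frac{((X-Z)\cdot\nu)^2}{|X-Z|^{n+2}}.
\end{equation}
Note that $\zeta\to0$. Put $\xi'=\xi-\zeta$ and $r'=|\xi'|$, and regard $f=\varphi_0(|X-Z|)$ as a function of $(r',y)$. Fix $\chi\in C_c^\infty((1,2))$ with $\int\chi=1$, and define
\[f_1(r',y)=\chi(r')\int_0^\infty f(t,y)\,dt,\qquad\psi(r',y)=\frac1{r'}\int_0^{r'}(f-f_1)(t,y)\,dt.\]
Then $\psi$ is a smooth function of $X$ supported in $B_3(Z)$, and $\partial_{r'}\psi/r'$ is bounded. We have $\partial_{r'}(r'\psi)=f-f_1$ and $|\nu_\xi|^2=1-|\nu_y|^2$. Hence
\[\dv_V(\psi\xi')=f-f_1+\psi|\nu_y|^2-(\xi'\cdot\nu)\Big(\frac{\partial_{r'}\psi}{r'}\,\xi'\cdot\nu+D_y\psi\cdot\nu_y\Big).\]
Let $e=(\xi'\cdot\nu)^2+|\nu_y|^2$. By (A),
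\[\Big|\int(f-f_1)\,d\mu\Big|\le C\int_{B_3(Z)}e+C\Ec^2.\]
On the support of $f_1$, the varifold consists of $N$ graphs over the $(r',y)$ half-space, with area element $1+O(e)$. The integral of $f_1$ over this half-space equals that of $f$, which is $\frac12$. Therefore
\[\int f\,d\mu\le\frac N2+C\int_{B_3(Z)}e+C\Ec^2.\]
Now $N/2=\theta\le\Theta(Z)$, and $\zeta\cdot\nu=S\zeta\cdot S^{-1}\nu_\xi$. So \eqref{mono}, \eqref{base} and Lemma \ref{l:first}(b) give
\[\mathcal D(Z)\le C(\Ec^2+|S\zeta|^2).\]
Next, $\zeta\cdot\nu=\xi\cdot\nu+(y-\eta)\cdot\nu_y-(X-Z)\cdot\nu$. Fix $s\in(0,\frac12)$. By Lemma \ref{l:first}(a), and since the $\bn_j$ span, we have for large $k$
\[cs^n|S\zeta|^2\le\int_{B_s(Z)}(\zeta\cdot\nu)^2\le C\Ec^2+Cs^{n+2}(\Ec^2+|S\zeta|^2),\]
with $c$ and $C$ independent of $s$. Choosing $s$ small proves \eqref{key}.

\emph{Step 3: boundary values.} Let $|\eta|\le2$. By Lemma \ref{l:first}(c) there are points $(\zeta_k,\eta_k)\in K_k$ converging to $(0,\eta)$. Let $\kappa$ be a limit point of $S\zeta_k/\Ec$; by \eqref{key}, $|\kappa|\le C$. Put $R=|(r,y-\eta)|$. On the $j$-th graph,
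\[\Ec^{-1}\big(X-(\zeta_k,\eta_k)\big)\cdot\nu\longrightarrow w_j-R\,\partial_Rw_j-\kappa\cdot\bn_j.\]
So \eqref{key} yields
\[\int_{\{r>0,\ R<1/2\}}R^{2-n}\Big|\partial_R\frac{w_j-\kappa\cdot\bn_j}R\Big|^2dr\,dy\le C.\]
Integrate along the rays in the cone $\{|y-\eta|<r\}$, starting from $R=\frac14$, where $w_j$ is bounded. The mean value property on balls inside this cone then gives
\[|w_j(r,\eta)-\kappa\cdot\bn_j|\le Cr^{1/2}\qquad\text{for }0<r\le\tfrac18.\]
As the $\bn_j$ span, $\kappa=\kappa(\eta)$ does not depend on the choices made. The estimate is uniform in $\eta$. Hence $w_j$ is continuous and bounded by $C$ on the closure of $B_2^+$, with
\[w_j(0,y)=\kappa(y)\cdot\bn_j.\]
Moreover $S\zeta_k/\Ec\to\kappa(\eta)$ for every sequence of points of $K_k$ converging to $(0,\eta)$. In particular $\kappa(0)=0$.

\emph{Step 4: boundary regularity.} Let $\varphi(r,y)$ be smooth, compactly supported in $\{r^2+|y|^2<4\}$, and independent of $r$ for $r<\tau_0$. Let $\psi=\partial_{y_l}\varphi$. For $a\in\R^2$, let $b=S^{-1}a$ and use the field $\psi b$ in (A). Since $|b|\Ec^2=o(\Ec)$,
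\[\int\partial_r\psi\;b\cdot e_r\,d\mu-\int(b\cdot\nu)(\nu\cdot D\psi)\,d\mu=o(\Ec).\]
The first integrand is supported in $\{r\ge\tau_0\}$. There $J=1+O(\Ec^2)$ and
\[b\cdot e_r=b\cdot e^{i\bar\vt_j}+(b\cdot ie^{i\bar\vt_j})(\vt_j-\bar\vt_j)+o(\Ec).\]
The constant term integrates to zero, because $\psi$ is a $y$-derivative. So the first integral, divided by $\Ec$, tends to
\[\sum_j(a\cdot\bn_j)\int\partial_r\psi\,\frac{w_j}r\,dr\,dy.\]
In the second integral, the set $\{r<\tau\}$, for $\tau<\tau_0$, contributes at most $C(\varphi,a)\tau^{1/2}\Ec$ when $k$ is large. This follows from \eqref{base} and Lemma \ref{l:first}(b), since only $\nu_y$ occurs there in $\nu\cdot D\psi$. On $\{r>\tau\}$ we have $b\cdot\nu\to a\cdot\bn_j$ and
\[-\Ec^{-1}\nu\cdot D\psi\longrightarrow Dw_j\cdot D\psi-\partial_r\psi\,\frac{w_j}r.\]
Let $k\to\infty$ and then $\tau\to0$. With $w=\sum_jw_j\bn_j$, we obtain $\int Dw\cdot D\psi=0$. Integration by parts gives
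\[\int_{B_2^+}w\,\Delta\partial_{y_l}\varphi\,dr\,dy=0.\]
Any test function even in $r$ is a limit of such $\varphi$, with $\Delta\partial_{y_l}\varphi$ converging boundedly and almost everywhere. So the even extension of $w$ has harmonic $y$-derivatives in the ball of radius $2$. Now $w(0,y)=(\sum_j\bn_j\otimes\bn_j)\kappa(y)$, and this matrix is invertible. Hence $\|\kappa\|_{C^3(B_1^{n-1})}\le C$. Boundary estimates for harmonic functions give
\begin{equation}\label{c2}
\|w_j\|_{C^2(B^+_{1/2})}\le C.
\end{equation}

\emph{Step 5: no concentration along $L$.} Let $Y\in L\cap B_{1/2}$, let $\tau$ be small, and let $\mathbf e_1,\dots,\mathbf e_{n-1}$ be the standard basis of $L$. Choose $Z^l=(\zeta^l,\eta^l)\in K_k$ with $Z^0\to Y$ and $Z^l\to Y+\tau\mathbf e_l$ for $l\ge1$. By \eqref{key},
\[\int_{B_{2\tau}(Y)}((X-Z^l)\cdot\nu)^2\le C\tau^{n+2}\Ec^2\qquad\text{for }0\le l\le n-1.\]
So the same bound holds for
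\[(Z^l-Z^0)\cdot\nu=(\eta^l-\eta^0)\cdot\nu_y+S(\zeta^l-\zeta^0)\cdot S^{-1}\nu_\xi.\]
Since $\kappa$ is Lipschitz, $|S(\zeta^l-\zeta^0)|\le C\tau\Ec$ for large $k$. By Lemma \ref{l:first}(b), it follows that $\int_{B_{2\tau}(Y)}|\nu_y|^2\le C\tau^n\Ec^2$. The same bound holds for
\[X\cdot\nu=(X-Z^0)\cdot\nu+\eta^0\cdot\nu_y+S\zeta^0\cdot S^{-1}\nu_\xi.\]
Cover $B_{1/4}\cap\{r<\tau\}$ by $C\tau^{1-n}$ such balls. This gives
\begin{equation}\label{noconc}
\limsup_k\int_{B_{1/4}\cap\{r<\tau\}}\frac{(X\cdot\nu)^2+|\nu_y|^2}{\Ec^2}+|S^{-1}\nu_\xi|^2\le C\tau.
\end{equation}

\emph{Step 6: conclusion.} Let $L''$ be spanned by the vectors $\mathbf e_l'=\mathbf e_l+\Ec S^{-1}\partial_l\kappa(0)$. These tend to $\mathbf e_l$, as $\Ec=o(\alpha_k)$. On the $j$-th graph, with $R=|(r,y)|$,
\[\Ec^{-1}\mathbf e'_l\cdot\nu\to\partial_{y_l}w_j(0)-\partial_{y_l}w_j,\qquad\Ec^{-1}X\cdot\nu\to w_j-R\,\partial_Rw_j.\]
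By \eqref{c2} and $w_j(0)=0$, these limits are $O(\rho)$ and $O(\rho^2)$ respectively on $B_\rho^+$. By \eqref{noconc}, a neighbourhood of $L$ contributes nothing in the limit. Using $L''$ in the definition of $\Ec(\rho)$, we get $\limsup_k\Ec(\rho)^2/\Ec^2\le C(\rho^2+\rho^\gamma)$.
\end{proof}

\subsection{Iteration}
We write $V_{Z,s}$ for the image of $V$ under $X\mapsto(X-Z)/s$.

\begin{lem}\label{l:drift}
Let $V_k$ be asymptotic to a model. If $s_k\in(0,1]$ and $\int_{s_k}^1\Ec(s)\frac{ds}s=o(\alpha_k)$, then $(V_k)_{0,s_k}$ is asymptotic to the same model, with the same $\alpha_k$.
\end{lem}

\begin{proof}
The condition on $H$ is preserved, since $s_k\le1$. For $f\in C^1_c(B_R)$ with $R\ge1$, let $I(s)=s^{-n}\int f(X/s)\,d\mu$. Using the field $f(X/s)X$ in (A), we find
\[|sI'(s)|\le s^{-n}\int\frac{|X\cdot\nu|}s\,|Df|(X/s)\,d\mu+C(R)\sup|f|\;s^\gamma\|H\|_{L^p(B_R)}.\]
By Lemma \ref{l:first}(d), $\int_{s_k}^1\Ec(Rs)\frac{ds}s=o(\alpha_k)$. Hence $I(s_k)-I(1)\to0$ whenever $|f|\le C$ and $|Df|\le C/\alpha_k$. So the weights, and for type II also the stretched measures, have the same limits at the two scales.

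For type II we also need the height bound. Take $f=\alpha_k^{-2}x_{n+1}^2\varphi^2$ with $\varphi\in C^1_c(B_R)$. Then $|Df|\le C\alpha_k^{-1}f^{1/2}$, so
\[|sI'(s)|\le C\alpha_k^{-1}\Ec(Rs)\,I(s)^{1/2}+o(1)s^\gamma.\]
Thus $(1+I)^{1/2}$ changes by $o(1)$ between $s_k$ and $1$, and $I(s_k)$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:junction}]
Translation by points $Z_k\in K_k\cap B_1$ keeps the sequence asymptotic to the model. This follows from Lemma \ref{l:first}(c) and, for type II, Lemma \ref{l:coarse}(c). Fix $\lambda\in(0,\frac1{32})$ with $C(8\lambda)^\gamma\le\frac14$, where $C$ is the constant of Lemma \ref{l:decay}. We claim that for large $k$
\begin{equation}\label{iter}
\Ec(Z,8\lambda^{i+1})\le\tfrac12\Ec(Z,8\lambda^i)\qquad\text{for all }Z\in K_k\cap B_1,\ i\ge0.
\end{equation}
If not, choose points $Z_k$ where this fails, and let $i_k$ be the first index at which it does. Up to that index the excess decays geometrically from $\Ec(Z_k,8)=o(\alpha_k)$. By Lemma \ref{l:drift}, the sequence $(V_k)_{Z_k,\lambda^{i_k}}$ is asymptotic to the model. Lemma \ref{l:decay} now gives a contradiction.

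By \eqref{iter}, $\Ec(Z,8s)\le Cs^\beta$ for some $\beta\in(0,\gamma]$. Also, $(V_k)_{Z_k,s_k}$ is asymptotic to the model for \emph{every} choice of $Z_k\in K_k\cap B_1$ and $s_k\in(0,1]$. So Lemmas \ref{l:first} and \ref{l:decay} hold uniformly in $Z$ and $s$. Fix a small $\eps>0$ and then a large $k$, and put $V=V_k$ and $K=K_k$. For all $Z\in K\cap B_1$ and $s\le1$:
\begin{itemize}
\item[(i)] in $B_{2s}(Z)$, each of the sets $K$ and $Z+L$ lies within $\eps s$ of the other;
\item[(ii)] in $B_4\cap\{r>\frac14\}$, the varifold $V_{Z,s}$ is the sum of $N$ graphs, made of sheet points, which are $\eps\alpha_k$-close to $\bC_k$ in $C^1$ and have $[\nu]_{C^{0,\gamma}}\le Cs^\beta$.
\end{itemize}

Choose $Z_0\in K$ near $0$. By (i), near $Z_0$ the set $K$ is a graph $\xi=g(y)$ with Lipschitz constant at most $2\eps$. Its domain contains a neighbourhood of the projection of $Z_0$. Indeed, otherwise we could apply (i) at a point of $K$ whose projection is nearest to a missing point, and find a nearer one.

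Every other point $(\xi,y)$ of the support near $Z_0$ is covered by (ii), with $Z=(g(y),y)$ and $s=|\xi-g(y)|$. Let $\omega\in\R^2$ be the direction of a half-hyperplane of $\bC$ for type I, and let $\omega=(\pm1,0)$ for type II. The sheets in the direction $\omega$ are then ordered graphs over the Lipschitz domain $\{(t,y):t>g(y)\cdot\omega\}$, with boundary $K$. By (ii), their gradients have uniformly bounded $C^{0,\beta}$ seminorms on balls whose radius is comparable to the distance to the boundary. Summing over chains of such balls shows that they are $C^{1,\beta}$ up to the boundary.

By (ii), two of these $N$ sheets have different tangent hyperplanes at $Z_0$. Extend them to $C^{1,\beta}$ hypersurfaces. Their intersection is an $(n-1)$-dimensional $C^{1,\beta}$ submanifold that contains $K$, and so agrees with $K$ near $Z_0$. Thus $Z_0$ is a junction, contrary to (B).
\end{proof}

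\section{Proof of the Minimum Distance Theorem subject to the induction hypotheses}

Suppose that an admissible sequence in $B_1$ converges to a classical cone of density $\theta$. Rotate so that the spine is $L$, and dilate by factors that tend to infinity slowly enough. The new sequence is asymptotic to a model of type I. This contradicts Proposition \ref{p:junction}. \qed

\section{Proof of the Sheeting Theorem subject to the induction hypotheses}\label{s:sheet}

Let $\theta=q$ be an integer.

\begin{prop}\label{p:linear}
If $v$ is a blow-up of a flat sequence and $K_\infty\ne\emptyset$, then $v^1=\dots=v^q=\bar v$.
\end{prop}

\begin{proof}
Suppose that $w=v^q-v^1$ is not identically zero. It vanishes on $K_\infty$, so there is a disk $D\subset\{w>0\}$ whose boundary contains an interior zero $z$ of $w$. By Lemma \ref{l:coarse}(b) and the maximum principle, $z\in K_\infty$. We may assume that $z=0$ and that $e_1$ is the inner normal of $D$ at $0$. Let $\ell$ be the affine function tangent to $\bar v$ at $0$. Put $\tilde v=(v^j-\ell)_j$ and
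\[\Lambda(\rho)=\|\rho^{-1}\tilde v(\rho\,\cdot)\|_{L^2(S^{n-1})}.\]
The Hopf lemma in $D$ gives $\Lambda(\rho)\ge c>0$ for small $\rho$.

\emph{Step 1: a homogeneous blow-up.} Inequality \eqref{hs} holds with $\tilde v^j$ in place of $v^j-\bar v(0)$. Hence, uniformly for $t$ in bounded subsets of $(0,\infty)$,
\[\Big\|\frac{\tilde v(t\rho\,\cdot)}{t\rho}-\frac{\tilde v(\rho\,\cdot)}\rho\Big\|_{L^2(S^{n-1})}\le o(1)\,|\log t|^{1/2}\qquad\text{as }\rho\to0.\]
So the functions $\tilde v(\rho x)/(\rho\Lambda(\rho))$ are bounded in $L^2_{\rm loc}(\R^n)$. Their averages tend to $0$. The differences of consecutive components are non-negative and subharmonic, and hence bounded in $W^{1,2}_{\rm loc}$. Along a sequence $\rho_i\to0$ we obtain a limit $u$ in $L^2_{\rm loc}$. It is non-zero, homogeneous of degree $1$, and has average zero.

This $u$ is itself a blow-up. To see this, move the graph of $\alpha_k\ell$ to $P$ by a rigid motion, dilate by $\rho_i^{-1}$, and choose $k=k(i)$ large. By \eqref{stretch} we obtain a flat sequence in $\R^{n+1}$, with scales $\alpha_{k(i)}\Lambda(\rho_i)$ and blow-up $u$. Its mean curvature is $O(\rho_i^\gamma\alpha_{k(i)}^2)$ in $L^p$. Since $\Lambda\ge c$, this is negligible compared with the square of the scale. We rename this sequence $V_k$, and its scales $\alpha_k$.

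\emph{Step 2: the form of $u$.} Each difference $d=u^{j+1}-u^j$ is continuous, non-negative and subharmonic, by Lemma \ref{l:coarse}(d). It is harmonic in $\{x_1>0\}$, which is the limit of the disks $\rho_i^{-1}D$. The boundary values of a non-negative harmonic function on a half-space are integrable against $(1+|y|)^{-n}dy$. By homogeneity they must vanish here. So $d$ is a multiple of $x_1$ on $\{x_1\ge0\}$.

On the hemisphere $S^{n-1}\cap\{x_1<0\}$, the function $d$ has zero boundary values. Subharmonicity and homogeneity give $\int|\nabla d|^2\le(n-1)\int d^2$ there. As $n-1$ is the first Dirichlet eigenvalue of the hemisphere, $d$ is a multiple of $x_1$ on this side too. Hence $u$ has the form \eqref{model}, with $a^+$ and $a^-$ not both zero.

\emph{Step 3: both are non-zero.} Suppose, for instance, that $a^-=0$. Let $\varphi(x)=\varphi_1(x_1)\varphi_2(y)$ be a test function with $\varphi_1=1$ near $0$ and $\int\varphi_2=1$. The field $\varphi e_1$ in (A) gives
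\[\int\partial_1\varphi\,d\mu-\int\nu_1(\nu\cdot D\varphi)\,d\mu=o(\alpha_k^2).\]
In $\{x_1>0\}$ we have $u^q>u^1$, so Lemma \ref{l:coarse}(b) applies. On compact subsets of $\{x_1<0\}$ the tilt integral is $o(\alpha_k^2)$, by \eqref{stretch} and \eqref{cacc}; there we use \eqref{lip} and a partition of unity. Put $\sigma=\sum_j(a_j^+)^2>0$. Since $\partial_1\varphi$ vanishes near $L$ and has integral zero,
\[\alpha_k^{-2}\int\partial_1\varphi\,d\mu\longrightarrow\frac\sigma2\int_{\{x_1>0\}}\partial_1\varphi\,dx=-\frac\sigma2.\]
By \eqref{cacc}, the set $\{|x_1|<\tau\}$ contributes at most $C\tau\alpha_k^2$ to the second integral, for large $k$. So the second integral, divided by $\alpha_k^2$, tends to $\sigma\int_{\{x_1>0\}}\partial_1\varphi\,dx=-\sigma$. This forces $\sigma=0$, a contradiction.

Thus $V_k$ is asymptotic to a model of type II, contrary to Proposition \ref{p:junction}.
\end{proof}

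Define the planar excess by
\[E(Z,s)^2=\min_\Pi\ s^{-n-2}\int_{B_s(Z)}\dist^2(X,\Pi)+s^\gamma\|H\|_{L^p(B_s(Z))},\]
where $\Pi$ ranges over the hyperplanes through $Z$.

\begin{lem}\label{l:flatdecay}
There are $\eps,\lambda\in(0,1)$ with the following property. If $V\in\Sc(B_s(Z))$, $\Theta(Z)\ge q$, $\mu(B_s(Z))\le(q+\frac12)\omega_ns^n$ and $E(Z,s)\le\eps$, then $E(Z,\lambda s)\le\frac12E(Z,s)$.
\end{lem}

\begin{proof}
Take $Z=0$ and $s=1$. Consider a sequence satisfying the hypotheses, with $\alpha_k=E(0,1)\to0$ and with $P$ as minimizing hyperplane. By the constancy theorem and the bounds on mass and density, it converges to $q|P|$. So it is flat, and $0\in K_\infty$. By Proposition \ref{p:linear} and Lemma \ref{l:coarse}, all the $v^j$ equal one harmonic function $\bar v$, with $\bar v(0)=0$ and $\int\bar v^2\le1$. Compare $V_k$ with the graph of $\alpha_kD\bar v(0)\cdot x$ and use \eqref{stretch}. For $\lambda<\frac14$ this gives
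\[\limsup_k\alpha_k^{-2}E(0,\lambda)^2\le C(n,q)\lambda^2+\lambda^\gamma.\]
Choose $\lambda$ so that the right-hand side is less than $\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sheet} for $q=\theta$]
By covering and rescaling, it suffices to treat $D=B^n_{1/2}$. Let $k$ be large and put $K=K_k\cap\overline B_{3/4}$. Below, $\eps_k$ denotes quantities that tend to $0$.

Let $Z\in K$. By monotonicity, the mass ratios at $Z$ are at most $q+\frac12$ for radii $s\le\frac18$. Also $E(Z,\frac18)\le\eps_k$. Iterating Lemma \ref{l:flatdecay}, we get $E(Z,s)\le\eps_ks^\beta$ for some $\beta\in(0,\gamma]$. By compactness, $V_k$ is close at each such scale to $q$ times the minimizing hyperplane. So the minimizing hyperplanes at comparable scales differ by at most $\eps_ks^\beta$. They converge to the graph $\Pi_Z$ of an affine function $\ell_Z$ with $|D\ell_Z|\le\eps_k$, and
\begin{equation}\label{camp}
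s^{-n-2}\int_{B_s(Z)}\dist^2(X,\Pi_Z)\le\eps_ks^{2\beta}\qquad\text{for }0<s\le\tfrac18.
\end{equation}
In particular $\Theta(Z)=q$, and the support in $B_{1/16}(Z)$ lies in a thin cone about $\Pi_Z$. So $Z$ is the only point of the support above $\pi(Z)$. We put $u^j(\pi(Z))=Z_{n+1}$ for all $j$.

Now let $x\in B^n_{5/8}\setminus\pi(K)$, and put $d=\dist(x,\pi(K))$. Suppose first that $d\le\frac1{100}$, and let $Z\in K$ realise this distance. The part of the support above $B^n_d(x)$ lies in $B_{3d}(Z)$, and has density less than $q$. Propositions \ref{p:strat} and \ref{p:small} apply at the scale $d$. So above $B^n_{d/4}(x)$ the varifold is the sum of $q$ ordered graphs $u^j$, with $|Du^j|\le\eps_k$. By \eqref{ell} and \eqref{camp},
\[[Du^j]_{C^{0,\beta}(B^n_{d/8}(x))}\le\eps_k.\]
If $d>\frac1{100}$, the same holds with $\frac1{100}$ in place of $d$, directly by those two propositions.

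The ordered functions $u^j$ are now defined on $B^n_{5/8}$. They are Lipschitz with constant $\eps_k$, and $V_k=\sum_j|\graph u^j|$ above this disk. For every $x\in B^n_{9/16}$ and small $s$ we have
\[\min_{\ell\text{ affine}}\ s^{-n-2}\int_{B^n_s(x)}|u^j-\ell|^2\,dx\le Cs^{2\beta}.\]
This follows from the H\"older bound if $s\le d/8$, and from \eqref{camp} otherwise. By Campanato's criterion, $u^j\in C^{1,\beta}$. Theorem \ref{t:high} and \eqref{ell} complete the proof.
\end{proof}

The induction is complete, so Theorems \ref{t:sheet} and \ref{t:md} hold in general.

\section{Proof of the regularity and compactness theorems}

\begin{proof}[Proof of Theorem \ref{t:reg}]
The statement is local, and the density is locally bounded. Apply Proposition \ref{p:strat} with $\theta$ large, and Theorem \ref{t:high}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cpt}]
By Allard's theorem a subsequence converges to an integral varifold $V$, which satisfies (A) by lower semicontinuity. Every tangent cone of $V$ is the limit of an admissible sequence of rescalings of the $V_k$. By Theorem \ref{t:md}, none of them is classical. The tangent cone at a junction is classical, so (B) holds.

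At a sheet point of $V$ the tangent cone is planar. So Theorem \ref{t:sheet} applies at a fixed small scale to all $V_k$ with $k$ large, and gives the stated convergence. Lemma \ref{l:lim}, applied in $U\setminus\Sigma_V$, gives (C).
\end{proof}

\section{Proof of Corollary \ref{c:BW}}

We use the definitions of \cite[Section 2.1]{BW}. A classical singularity is a point near which the \emph{support} is a union of three or more $C^{1,\beta}$ hypersurfaces-with-boundary that meet pairwise only along a common boundary, with some pair transverse. At a touching singularity the support is not a $C^1$ hypersurface, the point is not a classical singularity, and nearby the support is a union of two $C^{1,\beta}$ hypersurfaces. Hypothesis (III) says that near such a point, the set of points with the same density is $\Hc^n$-null.

We also use two elementary facts from that section. By (IV), the $C^1$ embedded part is smooth and $|H|$ equals one constant $h_0\ge0$ on it. By (V) and \cite[Remark 2.7]{BW}, every point has a neighbourhood in which the smoothly immersed part, taken with multiplicity $1$, satisfies the stability inequality for all ambient test functions supported away from the rest of the support.

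Call a point \emph{good} if the support near it is one smooth graph with $\Mc u=\pm h_0$, or two smooth graphs $u_-\le u_+$ with $\Mc u_\pm=\pm h_0\ne0$ that touch on a null set.

\smallskip\noindent\emph{Step 1: at most two sheets.} Let $\Omega$ be a domain, and suppose that a portion of the support over $\Omega$ consists of good points and is the union of the graphs of $u_1,\dots,u_q\in C^{1,\beta}(\overline\Omega)$. Suppose that all the $u_j$, and all their gradients, agree at a point $y\in\partial\Omega$ that is touched by a ball contained in $\Omega$.

Since the points are good, this portion is a union of smooth graphs $\tilde u_1\le\dots\le\tilde u_l$ over $\Omega$, which meet pairwise in null sets and satisfy $\Mc\tilde u_i=\epsilon_ih_0$ with $\epsilon_i=\pm1$. Each $D\tilde u_i$ is a continuous selection from the $Du_j$, so it is H\"older continuous on the ball. If $\epsilon_{i+1}h_0\le\epsilon_ih_0$, then $\tilde u_{i+1}-\tilde u_i$ is a non-trivial non-negative supersolution of a divergence form equation with H\"older coefficients. It vanishes to first order at $y$, which contradicts the Hopf lemma (use the barrier of Section \ref{s:high}). Hence either $l=1$, or $l=2$, $h_0>0$ and $(\epsilon_1,\epsilon_2)=(-1,1)$.

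\smallskip\noindent\emph{Step 2: sheet points are good.} We use induction on the density $q$ of the sheet point $X$. Write $V=\sum_{j=1}^q|\graph u_j|$ over a disk, and let $T=\{u_1=u_q\}$. If $T$ is a neighbourhood of $\pi(X)$, then $X$ is good by (IV).

Otherwise, the points above the complement of $T$ are good by induction. Step 1 applies on each component of this complement, with $l\geq2$. So the support is $\graph u_1\cup\graph u_q$, and off $T$ we have $\Mc u_1=-h_0$ and $\Mc u_q=h_0>0$. Thus $X$ is a touching singularity, and (III) shows that $T$ is null near $\pi(X)$. By Theorem \ref{t:high}, $u_1$ and $u_q$ are in $W^{2,p}$. They satisfy their equations almost everywhere, so they are smooth, and $X$ is good.

At a point of $T$ the two gradients agree and the two equations differ, so $D^2(u_q-u_1)\ne0$. By the implicit function theorem, $T$ lies locally in a smooth $(n-1)$-dimensional submanifold.

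It follows that (C) holds locally with $\delta=1$ and $W=|\spt\mu\setminus\Sigma_V|$.

\smallskip\noindent\emph{Step 3: there are no junctions.} Suppose that $X$ is a junction. Moving $X$ along $\Gamma$, we may assume that the number of distinct tangent half-hyperplanes has a local maximum at $X$. Near $X$ the $M_j$ then fall into at least three groups. Members of one group are tangent along $\Gamma$, and different groups meet only along $\Gamma$.

Write one group as graphs over a $C^{1,\beta}$ domain $\Omega$ in their common tangent hyperplane at $X$. By Steps 1 and 2, their union is one graph, or two graphs with $\Mc u_\pm=\pm h_0\ne0$. In the second case, extend $w=u_+-u_-$ by zero across $\partial\Omega$. Then $w\in C^1$, $w\ge0$, and $\dv(aDw)=2h_0\mathbf 1_\Omega$ weakly, where $a$ is H\"older continuous and equals the identity at $X$.

We claim that $w>0$ in $\Omega$ near $X$. Suppose that $x_i\in\Omega$ are zeros of $w$ converging to $X$. Let $y_i\in\partial\Omega$ be nearest to $x_i$, and put $d_i=|x_i-y_i|$. By Harnack's inequality, the functions $d_i^{-2}w(y_i+d_ix)$ are locally bounded. After a rotation, a subsequence converges locally uniformly to a function $w_\infty$ with
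\[\Delta w_\infty=2h_0\mathbf 1_{\{x_1>0\}},\qquad w_\infty=0\ \text{on }\{x_1<0\},\qquad w_\infty(e_1)=0.\]
The function $w_\infty-h_0\max\{x_1,0\}^2$ is harmonic and vanishes on a half-space, so it is zero. This contradicts $w_\infty(e_1)=0$, and the claim follows.

Hence the distinct graphs meet only along $\Gamma$ near $X$. So $X$ is a classical singularity, contrary to (II). This proves (B), and the corollary. \qed

\begin{rem}
If $h_0=0$, the argument never uses (III). So it also gives a proof, in Euclidean space, of the regularity theorem of \cite{Wic} for stationary varifolds with stable regular part and no classical singularities.
\end{rem}

\end{document}
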